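\documentclass{amsart}
\usepackage{fullpage}
\usepackage{amsfonts,amsthm,amsmath,amssymb,latexsym}

\def\S{\mathcal{H}}
\def\Qb{\overline{\mathbb Q}}
\def\GQ{G_{\mathbb Q}}
\def\GT{\widehat{GT}}
\def\P{{\mathbb P}^1}
\def\Outs{Out^{\sharp}(\hat G)}
\def\gon{{\rm gon}}
\def\dv{{\rm div}}
\newcommand{\st}[1]{\vskip .3cm\noindent{\bf #1}~~}

\begin{document}
\title{Galois theory of the punctured solenoid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The absolute Galois group of $\mathbb Q$ permutes the finite levels of the
punctured solenoid. So does the Grothendieck-Teichm\"uller group $\GT$,
which contains it and is defined by three equations. We prove that an
element of $\GT$ is Galois if and only if it preserves the gonality of the
levels. It is already enough that it take levels of bounded gonality to
levels of bounded gonality, or that it preserve the divisors of modular
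units, or that it preserve the order in the Jacobian of the difference of
two punctures. It follows that the equality of $\GT$ with the Galois group
is equivalent to an equality of dimensions of $\ell$-adic Lie groups, for
any one prime $\ell$. We also give a description of the Galois group in
which the equations of $\GT$ do not appear.
\end{abstract}

\maketitle

\section{Introduction}

Penner and \v{S}ari\'c \cite{PS} defined the {\it punctured solenoid} $\S$
as the inverse limit of the finite unbranched covers of a punctured
hyperbolic surface, and they developed its Teichm\"uller theory. The centers
of the cells in their decomposition of decorated Teichm\"uller space come
from finite covers of the modular curve, that is, from Grothendieck's
dessins d'enfant. Their list of open problems begins by asking how much
number theory the solenoid contains, and how the absolute Galois group
$\GQ=Gal(\Qb/{\mathbb Q})$ is related to its symmetries.

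Take as base surface the sphere punctured at $0,1,\infty$, and let $G$ be
its fundamental group. The profinite completion $\hat G$ acts on $\S$ by
isometries, transitively on the leaves. We call the compactified quotients
by open subgroups of $\hat G$ the {\it levels} of $\S$. An outer
automorphism $\sigma$ of $\hat G$ which respects the punctures takes each
level $X$ to a level $X^\sigma$, and each puncture $p$ of $X$ to a puncture
$p^\sigma$ of $X^\sigma$. By Belyi \cite{Be}, $\GQ$ embeds in the group
$\Outs$ of these outer automorphisms. The basic problem, which goes back to
Grothendieck \cite{Gr}, is to recognize its image.

Drinfeld \cite{Dr} and Ihara \cite{Ih} found three equations which are
satisfied by the image. They define the {\it Grothendieck-Teichm\"uller
group} $\GT$, so that
$$\GQ\subseteq\GT\subseteq\Outs ,$$
and it is not known whether the first inclusion is an equality. Mapping
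class groups of higher genus do not separate the two groups, since all of
$\GT$ acts on their completions \cite{Bo}, \cite{LNS}. Exact descriptions of
$\GQ$ have been obtained in two other ways. Pop \cite{Po}, and later Pop and
Topaz \cite{PT}, recover it as the automorphism group of a system of
fundamental groups of infinitely many algebraic surfaces, using birational
anabelian geometry in dimension two. Hoshi, Mochizuki and Tsujimura
\cite{HMT} construct its conjugacy class in $\GT$ by imposing conditions on
closed subgroups.

We show that one classical invariant of Riemann surfaces decides whether an
individual element of $\GT$ is Galois. Recall that the {\it gonality}
$\gon(X)$ is the least degree of a non-constant meromorphic function on $X$.

\st{Theorem 7.1}{\it For $\sigma\in\GT$, the following are equivalent.

\vskip .1cm
\noindent{\rm (i)} $\sigma\in\GQ$.

\noindent{\rm (ii)} $\gon(X^\sigma)=\gon(X)$ for every level $X$.

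\noindent{\rm (iii)} For each $k$, $\gon(X^\sigma)$ is bounded as $X$ ranges
over the levels of gonality at most $k$.

\noindent{\rm (iv)} If a divisor $D$ supported on the punctures of a level
has a non-zero multiple which is principal, then so does $D^\sigma$.

\noindent{\rm (v)} If $p,q$ are punctures of a level and $n(p-q)$ is
principal, then so is $n(p^\sigma-q^\sigma)$.

\noindent{\rm (vi)} If two levels $X_1,X_2$ are isomorphic as closed Riemann
surfaces, then so are $X_1^\sigma,X_2^\sigma$.}

\vskip .2cm

Thus $\GT=\GQ$ if and only if gonality is a $\GT$-invariant of dessins.
Condition (iii) shows that there is no intermediate behavior. An element of
$\GT$ which is not Galois must take some sequence of levels of bounded
gonality to a sequence whose gonality tends to infinity.

Condition (iv) concerns {\it modular units}, the functions on a level whose
zeros and poles are punctures. It can be read in first homology, and this
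turns the comparison of the two profinite groups into a linear problem. For
a closed subgroup $H$ of $\GT$ and a level $X$, let $d_\ell(H,X)$ be the
dimension of the $\ell$-adic Lie group through which the stabilizer of $X$
acts on the homology of the punctured surface (see Section 8).

\st{Theorem 8.2}{\it Let $H$ be a closed subgroup of $\GT$ which properly
contains $\GQ$. Then there is a level $X$ so that
$d_\ell(H,X)>d_\ell(\GQ,X)$ for every prime $\ell$. In particular,
$\GT=\GQ$ if and only if, for some prime $\ell$, we have
$d_\ell(\GT,X)=d_\ell(\GQ,X)$ for all levels $X$.}

\vskip .2cm

The same argument shows that an element of $\GT$ is Galois as soon as it
conjugates one decomposition group at a finite prime, or the commutator
subgroup of $\GQ$, into $\GQ$ (see Theorem 8.3).

If we keep track of punctures in condition (vi), then the equations of $\GT$
may be dropped. This describes $\GQ$ using only the solenoid.

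\st{Theorem 7.2}{\it An element $\sigma\in\Outs$ lies in $\GQ$ if and only
if it has the following property. Whenever an isomorphism $X_1\to X_2$ of
the closed Riemann surfaces underlying two levels takes punctures
$p_1,\ldots,p_n$ to punctures $q_1,\ldots,q_n$, where $n\geq 0$, some
isomorphism $X_1^\sigma\to X_2^\sigma$ takes each $p_i^\sigma$ to
$q_i^\sigma$.}

\vskip .2cm

We do not decide whether $\GT=\GQ$. The conditions above refer to the
conformal structure of the levels, and we do not know how to derive any of
them from the equations of $\GT$.

We next describe the proof and its sources. Mochizuki's Belyi
cuspidalization \cite{Mo}, in the form proved for $\GT$ by Tsujimura
\cite{Ts}, extends the action of $\sigma$ from levels and their punctures to
all branched covers of the sphere and all their algebraic points. Given a
function $f$ on $X$, the cyclic covers defined by $f^{1/n}$ have bounded
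gonality. If their transforms also have bounded gonality, then a lemma of
Tamagawa \cite{Ta} (see also \cite{CT}) produces a function of bounded
degree which is an eigenvector of the deck group. From it we construct a
function whose divisor is the transform of the divisor of $f$. Thus $\sigma$
preserves linear equivalence. A computation on a double cover then shows
that it preserves pencils, and this yields an automorphism of $\Qb$. The
last step follows the pattern of Uchida's reconstruction of a function field
\cite{Uc}. The principle that linear equivalence determines a curve is due
to Bogomolov, Korotiaev and Tschinkel \cite{BKT} and to Zilber \cite{Zi},
whose proof uses model theory. Since we may pass to covers, an elementary
argument suffices here.

This paper is organized as follows. Section 2 defines the transform of a
level, and Section 3 extends it to all branched covers. Section 4 proves
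that preservation of linear equivalence forces $\sigma$ to be Galois.
Section 5 treats gonality, and Section 6 treats modular units. Section 7
assembles the characterizations of $\GQ$, and Section 8 gives their
consequences in homology. Section 9 contains remarks and questions. The
results which we quote are stated in two appendices, on profinite groups and
on curves respectively.

\section{Preliminaries}

Let $\mathbb D$ be the unit disk, and let $G$ be the principal congruence
subgroup of level two in $PSL_2({\mathbb Z})$. It is free of rank two, and
${\mathbb D}/G$ is the sphere punctured at $0,1,\infty$. As in \cite{PS},
$$\S=({\mathbb D}\times\hat G)/G,\qquad g(z,t)=(gz,tg^{-1}),$$
and $\hat G$ acts on $\S$ by left multiplication in the second factor. If
$K<G$ has finite index and closure $\hat K$, then the quotient of $\S$ by
$\hat K$ is ${\mathbb D}/K$.

We write $\Qb\subset{\mathbb C}$ for the field of algebraic numbers. All
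curves are smooth, projective, connected and defined over $\Qb$, and points,
functions and maps are also taken over $\Qb$. Gonality, linear equivalence
and the existence of an isomorphism of pointed curves are unchanged upon
passing to $\mathbb C$. We write $\sim$ for linear equivalence. A divisor is
{\it torsion} if it has a non-zero multiple which is principal.

\st{Definition 2.1} A {\it branched cover} is a curve $X$ together with a
non-constant map $x:X\to\P$. Maps of branched covers are required to commute
with the maps to $\P$. A branched cover is a {\it level} if $x$ is
unramified outside $\{0,1,\infty\}$, and the points over $0,1,\infty$ are
then its {\it punctures}.

\vskip .2cm

Let $S\subset\P$ be a finite set containing $0,1,\infty$, and let $\Pi_S$ be
the profinite completion of the fundamental group of $\P({\mathbb C})-S$. A
{\it peripheral generator} at $a\in S$ is a conjugate in $\Pi_S$ of a small
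positive loop about $a$. The closed subgroup which it generates is a {\it
peripheral subgroup}. We use the standard facts that a peripheral subgroup
is its own normalizer, and that peripheral subgroups at distinct points are
not conjugate.

An isomorphism $\alpha:\Pi_S\to\Pi_{S'}$ is {\it type-preserving with
exponent} $\lambda\in\hat{\mathbb Z}^\times$ if there is a bijection
$a\mapsto a'$ from $S$ to $S'$ so that $\alpha$ takes a peripheral generator
at $a$ to the $\lambda$-th power of a peripheral generator at $a'$. All
homomorphisms of profinite groups are understood to be continuous.

Branched covers $X$ which are unramified outside $S$ correspond to
transitive finite $\Pi_S$-sets. The points of $X$ over $a\in S$ are the
orbits of a peripheral subgroup at $a$, and their ramification indices are
the lengths of these orbits. Using $\alpha$ to regard a $\Pi_S$-set as a
$\Pi_{S'}$-set, we obtain the {\it transform} $(X^\alpha,x^\alpha)$, which
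is unramified outside $S'$. We also obtain a bijection $p\mapsto p^\alpha$
from the points of $X$ over $S$ to the points of $X^\alpha$ over $S'$, and
we extend it linearly to divisors. Changing $\alpha$ by an inner
automorphism changes these data by a natural isomorphism.

\st{Lemma 2.2}{\it Let $\phi:Y\to X$ be a map of branched covers which are
unramified outside $S$.

\vskip .1cm
\noindent{\rm (a)} The transform $\phi^\alpha:Y^\alpha\to X^\alpha$ has the
same degree and the same deck group as $\phi$. For $q$ over $S$, we have
$\phi^\alpha(q^\alpha)=\phi(q)^\alpha$, and the ramification indices at $q$
and $q^\alpha$ agree. Hence the transform preserves genus and commutes with
pull-back and push-forward of divisors supported over $S$.

\noindent{\rm (b)} If $\phi$ is Galois with abelian group, then the local
monodromy of $\phi^\alpha$ at $p^\alpha$ is the $\lambda^{-1}$-th power of
the local monodromy of $\phi$ at $p$.}

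\st{Proof} Part (a) follows from the description by finite sets and the
Riemann-Hurwitz formula. In (b), $\phi$ is given by a homomorphism $c$ from
the open subgroup corresponding to $X$ onto the deck group, and
$\phi^\alpha$ is given by $c\circ\alpha^{-1}$. The map $\alpha^{-1}$ takes a
positive loop about $p^\alpha$ to a conjugate, in this subgroup, of the
$\lambda^{-1}$-th power of a positive loop about $p$. $\Box$

\vskip .3cm

Let $\Outs$ be the group of outer automorphisms of
$\hat G=\Pi_{\{0,1,\infty\}}$ which are type-preserving and fix each of
$0,1,\infty$. The exponent is a character $\lambda$ of this group. The
transform of a level by $\chi\in\GQ$ is obtained by applying $\chi$ to its
equations, and $p^\chi$ is the conjugate point.

\section{Refinement}

Any algebraic point of a level becomes a puncture when the map to the sphere
is followed by a suitable rational function. We use this to extend the
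transform to all points.

A non-constant map $\gamma:\P\to\P$ is {\it refining} if its critical values
and the points $\gamma(0),\gamma(1),\gamma(\infty)$ all lie in
$\{0,1,\infty\}$. A composition of refining maps is refining. With
$S=\gamma^{-1}\{0,1,\infty\}$, there are two homomorphisms
$\Pi_S\to\hat G$, each defined up to conjugation. One is the injection
$\gamma_*$. The other is the surjection $i_*$ given by filling in the points
of $S-\{0,1,\infty\}$.

\st{Definition 3.1} An element $\sigma\in\Outs$ is {\it refinable} if for
each refining map $\gamma$ there are a refining map $\gamma'$ and an
isomorphism $\alpha:\Pi_S\to\Pi_{S'}$, where
$S'=\gamma'^{-1}\{0,1,\infty\}$, so that up to conjugation
$$\gamma'_*\circ\alpha=\sigma\circ\gamma_*\qquad{\rm and}\qquad
i_*\circ\alpha=\sigma\circ i_*.$$

\vskip .1cm

The first equation implies that $\alpha$ is type-preserving with exponent
$\lambda(\sigma)$. The second then implies that it fixes $0,1,\infty$. By
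Tsujimura's theorem (Theorem A.2), every element of $\GT$ is refinable.

\st{Proposition 3.2}{\it Let $\sigma$ be refinable. There are a functor
$(X,x)\mapsto(X',x')$ on branched covers and injections $p\mapsto p'$ from
the points of $X$ to the points of $X'$ with the following properties.

\vskip .1cm
\noindent{\rm (a)} The assertions of Lemma 2.2 hold for all points and all
divisors, with $\lambda=\lambda(\sigma)$. A map $\phi'$ is unramified at
every point which is not of the form $q'$.

\noindent{\rm (b)} On levels and their punctures, this is the transform by
$\sigma$.

\noindent{\rm (c)} For each $(X,x)$ and each finite set $E\subset X$, there
are refining maps $\gamma,\gamma'$ so that $(X,\gamma\circ x)$ is a level
whose punctures include $E$, its transform by $\sigma$ is
$(X',\gamma'\circ x')$, and $p^\sigma=p'$ for $p\in E$.}

\st{Proof} Enumerate the points $a_1,a_2,\ldots$ of $\P$. Let $\gamma_0$ be
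the identity and put $\gamma_j=\delta_j\circ\gamma_{j-1}$, where $\delta_j$
is a refining map taking $\gamma_{j-1}(a_j)$ into $\{0,1,\infty\}$ (Theorem
A.1). The finite sets $S_j=\gamma_j^{-1}\{0,1,\infty\}$ increase and exhaust
$\P$.

We construct refining maps $\gamma_j'$, with increasing sets
$S_j'=\gamma_j'^{-1}\{0,1,\infty\}$, and isomorphisms
$\alpha_j:\Pi_{S_j}\to\Pi_{S_j'}$. They will satisfy
$\gamma'_{j*}\circ\alpha_j=\sigma\circ\gamma_{j*}$ up to conjugation, and
$\alpha_j$ will induce $\alpha_{j-1}$ upon filling in the new points. Let
$\gamma_0'$ be the identity, and let $\alpha_0$ represent $\sigma$.

Suppose that $\gamma'_{j-1}$ and $\alpha_{j-1}$ are given. Use
$\gamma_{j-1}$ and $\gamma'_{j-1}$ to identify $\Pi_{S_{j-1}}$ and
$\Pi_{S'_{j-1}}$ with open subgroups $A$ and $A'$ of $\hat G$. Some
representative $\dot\sigma$ of $\sigma$ restricts to
$\alpha_{j-1}:A\to A'$. Definition 3.1 applied to $\delta_j$ gives a
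refining map $\delta_j'$ and an isomorphism $\beta:\Pi_R\to\Pi_{R'}$, where
$R$ and $R'$ are the preimages of $\{0,1,\infty\}$ under $\delta_j$ and
$\delta'_j$. Since $i_*$ is surjective, we may change $\beta$ by an inner
automorphism so that $i_*\circ\beta=\dot\sigma\circ i_*$ holds exactly.

Put $\gamma'_j=\delta'_j\circ\gamma'_{j-1}$. The cover
$\gamma_{j-1}:\P-S_j\to\P-R$ is a restriction of the cover corresponding to
$A$, so $\Pi_{S_j}=i_*^{-1}(A)\subseteq\Pi_R$. Likewise
$\Pi_{S'_j}=i_*^{-1}(A')\subseteq\Pi_{R'}$. Let $\alpha_j$ be the
restriction of $\beta$ to these subgroups. It induces
$\dot\sigma|_A=\alpha_{j-1}$, and the equation
$\delta'_{j*}\circ\beta=\sigma\circ\delta_{j*}$ restricts to the required
equation for $\gamma_j$. This completes the induction.

Given $X$ and $p$, choose $j$ so that $S_j$ contains $x(p)$ and the critical
values of $x$, and set $X'=X^{\alpha_j}$ and $p'=p^{\alpha_j}$. By the
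compatibility of the $\alpha_j$, this does not depend on $j$. Now (a)
follows from Lemma 2.2, (b) is the case $j=0$, and (c) holds with
$\gamma=\gamma_j$ for large $j$. $\Box$

\vskip .3cm

In the next three sections we fix a refinable $\sigma$ and an extension
$X\mapsto X'$ as in the proposition.

\section{Linear equivalence}

In this section we assume:

\vskip .2cm
\noindent (L)~~On every branched cover, if $D$ is principal, then $D'$ is
principal.
\vskip .2cm

\noindent For a non-constant function $f$ on $X$ and $t\in\P$, let $F_t$
denote the fiber of $f$ over $t$, counted with multiplicities. By (L), the
divisors $F_t'$ lie in one complete linear system. We first show that they
lie in a pencil.

\st{Lemma 4.1}{\it Assume {\rm (L)}. For each non-constant function $f$ on a
branched cover $X$, there is a unique function $f'$ on $X'$ whose fibers
over $0,1,\infty$ are $F_0',F_1',F_\infty'$. Every $F_t'$ is a fiber of
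$f'$.}

\st{Proof} The divisors $F_t'$ are pairwise disjoint. It is therefore enough
to find some function having all of them as fibers, since it can then be
normalized by a M\"obius transformation. Changing $f$ by a M\"obius
transformation, we may assume that $F_0$ and $F_\infty$ are reduced.

Let $\pi:Y\to X$ be the double cover defined by $w^2=f$, and let $E_r$ be
the fiber of $w$ over $r$. Then $\pi^*F_0=2E_0$ and
$\pi^*F_\infty=2E_\infty$, and $\pi_*E_r=F_{r^2}$ for all $r$. By (L), there
are functions $u$ on $X'$ and $v$ on $Y'$ with
$$\dv(u)=F_0'-F_\infty',\qquad \dv(v)=E_0'-E_\infty'.$$
The functions $v^2$ and $u$ have the same divisor on $Y'$, so we may scale
$u$ to get $v^2=u$. Since $u$ has a simple zero on $X'$, the function $v$
does not descend to $X'$. Thus the involution of $Y'$ takes $v$ to $-v$.

Let $r\neq 0,\infty$. By (L), there is a function $h$ on $Y'$ with divisor
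$E_r'-E_\infty'$. Write $h=a+bv$ for functions $a,b$ on $X'$. The divisor
$E_\infty'$ is invariant under the involution, so it bounds the poles of
both $a$ and $bv$. Hence $E_0'$ bounds the poles of $b$ on $Y'$.

The divisors $E_0'$ and $E_\infty'$ are reduced and consist of ramification
points, at which a function from $X'$ has even order. Therefore $a$ and $b$
have no poles and are constant, and $b\neq0$ because $h$ is not constant.
The norm $a^2-b^2u$ of $h$ has divisor $F'_{r^2}-F'_\infty$. Thus
$F'_{r^2}$ is a fiber of $u$. $\Box$

\vskip .3cm

For $f=x$, the function given by the lemma is the map $x'$ of Proposition
3.2, so the notation is consistent.

\st{Lemma 4.2}{\it Assume {\rm (L)}. There is $\chi\in\GQ$ so that
$$f'(p')=\chi(f(p))$$
for every branched cover $X$, every non-constant function $f$ on $X$ and
every $p\in X$. Here $\chi(\infty)=\infty$.}

\st{Proof} Fix $X$ and distinct points $p,q$, and consider the group of
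functions having neither a zero nor a pole at $p$ or $q$. Assign to $f$ in
this group the number $f'(p')/f'(q')$, or the number $1$ if $f$ is constant.
This number can be computed from any function with divisor $(\dv f)'$, so
the assignment is a homomorphism. By Lemma 4.1, its value is $1$ whenever
$f(p)=f(q)$. The ratio $f(p)/f(q)$ takes every non-zero value, and so there
is an endomorphism $\chi_{p,q}$ of $\Qb^\times$ with
$$f'(p')/f'(q')=\chi_{p,q}\bigl(f(p)/f(q)\bigr).$$

Taking reciprocals shows that $\chi_{p,q}=\chi_{q,p}$. If $r$ is a third
point, then a function with the values $a,1,1$ at $p,q,r$ shows that
$\chi_{p,q}(a)=\chi_{p,r}(a)$. Thus $\chi=\chi_{p,q}$ is independent of $p$
and $q$. Set $\chi(0)=0$ and $\chi(\infty)=\infty$. The asserted formula
holds by the normalization of $f'$ when $f(p)\in\{0,1,\infty\}$. Otherwise
it follows by taking $q$ with $f(q)=1$.

The uniqueness in Lemma 4.1 gives $(1-f)'=1-f'$, whence
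$\chi(1-a)=1-\chi(a)$ for all $a\in\Qb$. Since $\chi(-1)^2=1$ and
$1-\chi(-1)=\chi(2)\neq0$, we have $\chi(-1)=-1$. For $a\neq0$, it follows
that
$$\chi(a+b)=\chi(a)\bigl(1-\chi(-b/a)\bigr)=\chi(a)+\chi(b).$$
So $\chi$ is an endomorphism of the field $\Qb$, and hence an automorphism.

Finally, take $f=x$. For $a=x(p)$, we get $\chi(a)=x'(p')=a'$, where
$a\mapsto a'$ is the injection attached to the trivial cover of $\P$. Thus
$\chi$ does not depend on $X$. $\Box$

\st{Theorem 4.3}{\it If {\rm (L)} holds, then $\sigma\in\GQ$.}

\st{Proof} Take $\chi$ from Lemma 4.2, and let $(X,x)$ be a level of degree
$d$. Choose a non-constant function $y$ which generates the function field
of $X$ over $\Qb(x)$. It satisfies an irreducible polynomial equation
$P(x,y)=0$ of degree $d$ in $y$. Let $P^\chi$ be obtained by applying $\chi$
to the coefficients.

By Lemma 4.2, the function $P^\chi(x',y')$ vanishes at infinitely many
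points $p'$, so it is zero. Since $P^\chi$ is irreducible and $x'$ has
degree $d$, the level $X^\sigma=X'$ is isomorphic over $\P$ to $X^\chi$.

In particular, $\sigma$ and $\chi$ act in the same way on the open normal
subgroups of $\hat G$. By Jarden's theorem (Theorem A.3), they are equal as
outer automorphisms. $\Box$

\section{Gonality}

We next deduce (L) from a bound on gonality. The following is a special case
of an argument of Tamagawa \cite{Ta}, and we include its proof.

\st{Lemma 5.1}{\it For each $k$ there is $n_0(k)$ with the following
property. Let $Y$ be a curve of gonality at most $k$, and let $\Delta$ be a
cyclic group of automorphisms of $Y$ which fixes a point and has order
$n>n_0(k)$. Then $Y$ carries a non-constant function $w$ of degree at most
$k$ which is an eigenvector of $\Delta$.}

\st{Proof} Let $h$ be a non-constant function of degree at most $k$, and let
$L$ be the field generated over $\Qb$ by the translates of $h$ under
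$\Delta$. We reach $L$ from $\Qb(h)$ by a chain of proper extensions, each
adjoining one translate. The chain has at most $\log_2k$ steps. By the
Castelnuovo-Severi inequality (Theorem B.1), a step starting from a field of
genus $g$ gives a field of genus at most $kg+k^2$. Hence the genus of the
curve $Z$ with function field $L$ is at most a constant $c(k)$.

The map $Y\to Z$ is $\Delta$-equivariant and has degree at most $k$. The
image of $\Delta$ in $Aut(Z)$ therefore has order at least $n/k$, and it
fixes a point. Such a group has order at most $6$ if $Z$ has genus one, and
at most $84\,c(k)$ if $Z$ has larger genus. Thus $Z$ is a sphere when
$n>k(84\,c(k)+6)$. A finite cyclic group acts on the sphere by rotations in
a suitable coordinate $w$, and this is the required function. $\Box$

\st{Theorem 5.2}{\it Suppose that for each $d$, $\gon(X')$ is bounded as $X$
ranges over the branched covers of gonality at most $d$. Then {\rm (L)}
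holds.}

\st{Proof} First let $D=\dv(f)$, where $f$ is a function of degree $d\geq1$
on $X$ with only simple zeros and poles. For $n\geq1$, let
$\pi:Y_n\to X$ be the cyclic cover of degree $n$ defined by $f^{1/n}$, and
let $\Delta$ be its deck group. The function $f^{1/n}$ has degree $d$ on
$Y_n$. By hypothesis there is a $k$ with $\gon(Y_n')\leq k$ for all $n$. Fix
a multiple $n$ of $k!$ which exceeds both $2k$ and $n_0(k)$.

The cover $\pi$ is unramified off the support of $D$. Its local monodromy is
one and the same generator of $\Delta$ at all zeros of $f$, and it is the
inverse generator at all poles. By Proposition 3.2(a), the same is true of
$\pi':Y_n'\to X'$ with respect to the positive and negative parts of $D'$.
Call the generator $\epsilon$. Write $\pi'^*D'=n(E_+-E_-)$, where $E_+$ and
$E_-$ are reduced, effective and disjoint. There is then a primitive $n$-th
root of unity $\zeta$ so that $\epsilon$ has derivative $\zeta$ at each
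point of $E_+$ and derivative $\zeta^{-1}$ at each point of $E_-$.

Take an eigenfunction $w$ on $Y_n'$ from Lemma 5.1. Its divisor is
$\Delta$-invariant. Orbits outside $E_+\cup E_-$ have $n>k$ points, so $w$
has no zeros or poles there. Let $b$ be the order of $w$ at one point of
$E_+$. Comparing leading terms at that point gives
$w\circ\epsilon=\zeta^bw$. The same comparison at the other fixed points
shows that, modulo $n$, the order of $w$ is $b$ on $E_+$ and $-b$ on $E_-$.
All these orders have absolute value at most $k$, and $n>2k$. Therefore
$$\dv(w)=b(E_+-E_-),\qquad 1\leq|b|\leq k.$$

By the choice of $n$, the integer $b$ divides $n$. The function $w^{n/b}$ is
invariant under $\epsilon$ and has divisor $\pi'^*D'$. It descends to a
function on $X'$ with divisor $D'$, as required.

It remains to write an arbitrary non-zero principal divisor
$D=\sum_{i=1}^r(p_i-q_i)$, with $p_i\neq q_i$, as a sum of divisors of the
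kind just treated. Let $g$ be the genus of $X$. Choose a reduced effective
divisor $A_0$ of degree $2g+1$ which avoids all the $p_i$ and $q_i$. Linear
systems of this degree have no base points when complete. We may therefore
choose successively reduced effective divisors $A_i\sim A_{i-1}+p_i-q_i$,
each avoiding all the points used before. Then $A_r\sim A_0$, and
$$D=(A_r-A_0)+\sum_{i=1}^r(A_{i-1}+p_i-q_i-A_i).$$
Each summand is principal and has all its non-zero coefficients equal to
$\pm1$. $\Box$

\section{Modular units}

Suppose we know only that the transform of a principal divisor is torsion.
There is then no bound on the degree of the resulting function, and the
argument of Section 4 does not apply. The Manin-Mumford theorem restores
control of gonality. The last step of the next proof is the argument of
Abramovich-Harris \cite{AH} and Frey \cite{Fr}.

\st{Proposition 6.1}{\it Suppose that on every branched cover, $D'$ is
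torsion whenever $D$ is principal. Then $\gon(X')\leq2\,\gon(X)$ for every
branched cover $X$.}

\st{Proof} Let $F_t$ be the fibers of a function of degree $d=\gon(X)$. The
divisors $F_t'$ are effective, pairwise disjoint and of degree $d$. If two
of them are linearly equivalent, then $\gon(X')\leq d$.

Otherwise, let $W$ be the closed subvariety of the Jacobian of $X'$
consisting of the classes $[E-F'_\infty]$ with $E$ effective of degree $d$.
It contains the infinitely many torsion points $[F_t'-F_\infty']$. By
Raynaud's theorem (Theorem B.2), it contains a translate $[E_0-F'_\infty]+A$
of an abelian subvariety $A$ of positive dimension.

For each $a\in A$, choose an effective divisor $E_a$ with $[E_a-E_0]=a$.
Then $E_a+E_{-a}\sim2E_0$. The $E_a$ are distinct, and a given effective
divisor contains only finitely many effective divisors. So the linear system
of $2E_0$ is infinite, and $\gon(X')\leq2d$. $\Box$

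\vskip .3cm

If the order of torsion is respected, then divisors supported at two points
suffice. The double cover used below is the one that occurs in Abel's study
of the polynomial Pell equation.

\st{Proposition 6.2}{\it Suppose that on every branched cover, $n(p'-q')$ is
principal whenever $n(p-q)$ is principal. Then $2D'$ is principal whenever
$D$ is principal.}

\st{Proof} Let $f$ be a function on $X$ with polar divisor $np$, where
$n\geq1$, and let $F_a$ and $F_b$ be two distinct reduced fibers over finite
values. We claim that
\begin{equation}\label{pell}
F_a'+F_b'\sim2np'.
\end{equation}

After an affine change of $f$, we may take $a=2$ and $b=-2$. The equation
$w+w^{-1}=f$ defines a double cover $Y\to X$ which is branched exactly at
the $2n$ points of $F_a+F_b$. The divisor of $w$ is $n(p_0-p_\infty)$, where
$p_0,p_\infty$ are the two points over $p$. By hypothesis, there is a
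function $v$ on $Y'$ with divisor $n(p_0'-p_\infty')$.

The involution $\iota$ of $Y'$ exchanges $p_0'$ and $p'_\infty$. Thus
$v\cdot(v\circ\iota)$ is constant, and we scale $v$ to make this constant
one. Then $u=v+v^{-1}$ descends to $X'$, where it has polar divisor $np'$.
At each fixed point of $\iota$ we have $v=\pm1$. Hence $u^2-4$ vanishes at
the $2n$ points of $F_a'+F_b'$. It has polar divisor $2np'$, and
(\ref{pell}) follows.

Adding two instances of (\ref{pell}) and subtracting a third gives
$2F_a'\sim2np'$. This proves the proposition for principal divisors of the
form $R-(\deg R)p$, with $R$ reduced, effective and not containing $p$.

These divisors generate the group of all principal divisors. Indeed, every
function is a quotient of two functions which are regular away from $p$. It
therefore suffices to treat a principal divisor $q_1+\cdots+q_r-rp$, where
the $q_i\neq p$ may be repeated. For large $N$, choose pairwise disjoint
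reduced effective divisors $R_i\sim Np-q_i$ which avoid $p,q_1,\ldots,q_r$.
Then
$$\sum_iq_i-rp=\sum_i(q_i+R_i-Np)-\Bigl(\sum_iR_i-r(N-1)p\Bigr),$$
and each term on the right is a principal divisor of the required form.
$\Box$

\section{The absolute Galois group}

We now return from branched covers to the levels of $\S$.

\st{Theorem 7.1}{\it For $\sigma\in\GT$, and more generally for any
refinable $\sigma\in\Outs$, the conditions {\rm (i)-(vi)} of the
Introduction are equivalent.}

\st{Proof} An automorphism of $\Qb$ preserves gonality, linear equivalence
and isomorphism of curves. Thus (i) implies all the other conditions. Also,
(ii) implies (iii).

By Proposition 3.2(c), a branched cover with finitely many chosen points is
a level with these points among its punctures, and the two transforms agree.
Hence each of (iii), (iv) and (v) implies the corresponding statement for
all branched covers and all points. Therefore (v) implies (iv) by
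Proposition 6.2, and (iv) implies (iii) by Proposition 6.1. By Theorems 5.2
and 4.3, (iii) implies (i).

Finally, assume (vi). Let $(X,x)$ be a level, and let $f$ be a function on
$X$ of degree $\gon(X)$. Choose a refining map $\gamma$ which takes the
critical values of $f$ into $\{0,1,\infty\}$. Then $f$ is a map of levels
from $(X,\gamma\circ f)$ to $(\P,\gamma)$. By Lemma 2.2(a), the transform of
$(X,\gamma\circ f)$ maps with degree $\gon(X)$ to a curve of genus zero. By
(vi), this transform is isomorphic as a curve to the transform of $(X,x)$.
So $\gon(X^\sigma)\leq\gon(X)$, and (iii) holds. $\Box$

\vskip .3cm

The equations of $\GT$ were used only to ensure refinability. The pointed
form of (vi) ensures it as well.

\st{Theorem 7.2}{\it An element $\sigma\in\Outs$ lies in $\GQ$ if and only
if it has the following property. Whenever an isomorphism $X_1\to X_2$ of
the closed Riemann surfaces underlying two levels takes punctures
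$p_1,\ldots,p_n$ to punctures $q_1,\ldots,q_n$, where $n\geq 0$, some
isomorphism $X_1^\sigma\to X_2^\sigma$ takes each $p_i^\sigma$ to
$q_i^\sigma$.}

\st{Proof} Elements of $\GQ$ have the property. Conversely, the property
includes (vi), so by Theorem 7.1 it suffices to prove that $\sigma$ is
refinable.

Let $\gamma$ be a refining map. The transform of the level $(\P,\gamma)$ has
genus zero. Choose the coordinate on it in which the transforms of the
punctures $0,1,\infty$ are again $0,1,\infty$. It is then $(\P,\gamma')$ for
a refining map $\gamma'$. A representative of $\sigma$ restricts to a
type-preserving isomorphism $\alpha:\Pi_S\to\Pi_{S'}$, in the notation of
Definition 3.1. The kernel of $i_*$ is the closed normal subgroup generated
by the peripheral generators at the points other than $0,1,\infty$. Hence
$i_*\circ\alpha=\tau\circ i_*$ for some $\tau\in\Outs$, and we must show
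that $\tau=\sigma$.

Let $(X,x)$ be a level. The transform of $(X,\gamma\circ x)$ by $\sigma$ is
$(X^\tau,\gamma'\circ x^\tau)$, and it takes a puncture $p$ of $(X,x)$ to
$p^\tau$. Apply the property to the identity map between the levels $(X,x)$
and $(X,\gamma\circ x)$, using all the punctures of the first. We obtain an
isomorphism $X^\sigma\to X^\tau$ taking each $p^\sigma$ to $p^\tau$.

Under this isomorphism, $x^\sigma$ and $x^\tau$ have the same divisor and
take the value $1$ at a common point. So they are equal. Thus $\sigma$ and
$\tau$ act in the same way on isomorphism classes of levels, and
$\sigma=\tau$ by Theorem A.3. $\Box$

\section{Homology of the levels}

For a closed subgroup $H$ of $\GT$, let $\tilde H$ denote its preimage in
$Aut(\hat G)$. Since $\hat G$ has trivial center and the Galois action is
faithful, $\tilde G_{\mathbb Q}$ is the arithmetic fundamental group of
$\P-\{0,1,\infty\}$ over $\mathbb Q$.

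Let $X$ be a level, let $U$ be the complement of its punctures, and let
$\hat K<\hat G$ be a corresponding open subgroup. The elements of $\tilde H$
which preserve $\hat K$ and fix every puncture form an open subgroup $H_X$.
It acts on $H_1(U,{\mathbb Z}_\ell)$, which is the maximal abelian
pro-$\ell$ quotient of $\hat K$. The image is a compact $\ell$-adic Lie
group, and we let $d_\ell(H,X)$ be its dimension.

Let $\Lambda$ be $\hat{\mathbb Z}$ or ${\mathbb Z}_\ell$. The {\it residue}
of a homomorphism $c:\hat K\to\Lambda$ is $\sum_pc(g_p)\,p$, where $g_p$ is
a positive loop about the puncture $p$. We say that an element $a$ of the
preimage of $\GT$ {\it fixes} $c$ if it preserves $\hat K$ and
$c\circ a=\lambda(a)c$. For Galois elements, this is invariance in
$H^1(U,\Lambda(1))$.

\st{Lemma 8.1}{\it Let $\sigma\in\GT-\GQ$, with representative
$\dot\sigma$. There are a level $X$ and a homomorphism
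$c:\hat K\to\hat{\mathbb Z}$ with the following properties. An open subgroup
of $\tilde G_{\mathbb Q}$ fixes $c$. The residue of
$$c'=\lambda(\sigma)\,c\circ\dot\sigma^{-1}:\dot\sigma(\hat K)\to
\hat{\mathbb Z}$$
is an integral divisor of degree zero on $X^\sigma$ which is not torsion.}

\st{Proof} By Theorem 7.1, there is a modular unit $u$ on some level $X$
whose divisor $D$ has a transform $D^\sigma$ which is not torsion. Let $c$
be the continuous extension of the winding number of $u$. It has residue
$D$, and an open subgroup of $\tilde G_{\mathbb Q}$ fixes it by Theorem B.3.
The element $\dot\sigma^{-1}(g_{p^\sigma})$ is conjugate in $\hat K$ to the
$\lambda(\sigma)^{-1}$-th power of $g_p$. Hence $c'$ has residue
$D^\sigma$. $\Box$

\vskip .3cm

Notice that if $a$ fixes $c$, then $\dot\sigma a\dot\sigma^{-1}$ fixes $c'$.
The same holds for the ${\mathbb Z}_\ell$-components $c_\ell$ and $c'_\ell$.

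\st{Theorem 8.2}{\it Let $H$ be a closed subgroup of $\GT$ which properly
contains $\GQ$. Then there is a level $X$ so that
$d_\ell(H,X)>d_\ell(\GQ,X)$ for every prime $\ell$. In particular,
$\GT=\GQ$ if and only if, for some prime $\ell$, we have
$d_\ell(\GT,X)=d_\ell(\GQ,X)$ for all levels $X$.}

\st{Proof} Apply Lemma 8.1 to some $\sigma\in H-\GQ$, and suppose that the
two dimensions agree for the resulting $X$ and some $\ell$. Let $A_0$ be an
open subgroup of $(\GQ)_X$ which fixes $c$. Its image in
$GL(H_1(U,{\mathbb Z}_\ell))$ is a closed subgroup of full dimension in the
image of $H_X$, so it is open there. Let $A$ be the preimage of this image
in $H_X$.

The $\ell$-component of $\lambda(a)$, for $a\in H_X$, is the eigenvalue of
$a$ on the homology class of a loop about a puncture. This class is non-zero
because $X$ has at least three punctures. Whether $a$ fixes $c_\ell$
therefore depends only on its action on homology. It follows that all of $A$
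fixes $c_\ell$.

Thus $\dot\sigma A\dot\sigma^{-1}$ is an open subgroup of $\tilde H$ which
fixes $c'_\ell$. It contains an open subgroup of $\tilde G_{\mathbb Q}$, so
$c'_\ell$ is Galois invariant over some number field $k$ of definition for
$X^\sigma$ and its punctures. By Theorem B.3, the class of its residue is
divisible by every power of $\ell$ in the group of $k$-points of the
Jacobian. This group is finitely generated by the Mordell-Weil theorem. The
residue is therefore torsion, contrary to Lemma 8.1. $\Box$

\st{Theorem 8.3}{\it Let $k$ be a subfield of $\Qb$. Assume that for every
abelian variety $J$ over a finite extension $k_1$ of $k$, the group
$\bigcap_{n\geq1}nJ(k_1)$ is torsion. If $\sigma\in\GT$ and
$\sigma^{-1}Gal(\Qb/k)\sigma\subseteq\GQ$, then $\sigma\in\GQ$.}

\st{Proof} Suppose that $\sigma\notin\GQ$, and take $c,c'$ from Lemma 8.1.
Put $H=Gal(\Qb/k)$. Since
$\dot\sigma^{-1}\tilde H\dot\sigma\subseteq\tilde G_{\mathbb Q}$, an open
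subgroup of $\dot\sigma^{-1}\tilde H\dot\sigma$ fixes $c$. Hence an open
subgroup of $\tilde H$ fixes $c'$. By Theorem B.3, the class of the residue
of $c'$ lies in $\bigcap_nnJ(k_1)$, where $J$ is the Jacobian of $X^\sigma$
and $k_1$ is a suitable finite extension of $k$. So the residue is torsion,
which is a contradiction. $\Box$

\st{Remark 8.4} The hypothesis holds when $k$ embeds in a finite extension
of ${\mathbb Q}_p$, because the points of an abelian variety over a $p$-adic
field form a profinite group. It also holds for the maximal abelian
extension of $\mathbb Q$ by \cite{HMT}. That paper treats related rigidity
questions for fields which satisfy a condition of this kind for abelian
varieties together with a further condition for tori.

\section{Concluding Remarks and Questions}

The main question is whether the equations of $\GT$ imply any of the
conditions (ii)-(vi). Condition (iv) is automatic for a unit which comes
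from an intermediate level of genus zero, since the transform of that level
again has genus zero. The difficulty lies with units whose existence has no
evident topological explanation. A single such unit, together with an
element of $\GT$ taking its divisor to a divisor of infinite order, would
show that $\GT\neq\GQ$. By Theorem 7.1, this is the only way in which the
two groups can differ.

Condition (iii) involves every bound $k$. Is there one value of $k$ which
suffices? For instance, must an element of $\GT$ which takes hyperelliptic
levels to hyperelliptic levels be Galois? One may also ask, in the spirit of
the Ehrenpreis Conjecture, whether the conclusion of (vi) can be weakened to
a uniform bound on the Teichm\"uller distance between $X_1^\sigma$ and
$X_2^\sigma$.

We have worked with automorphisms of the whole group $\hat G$. Elements of
the modular group of \cite{PS} give only isomorphisms between its open
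subgroups. Is every type-preserving isomorphism between open subgroups which
preserves gonality the composition of a Galois element and a conformal
automorphism of $\S$? Our proof does not reach this statement, because we
have no analogue of Proposition 3.2 for such isomorphisms.

\section*{Appendix A-The Grothendieck-Teichm\"uller group}

Let $g_0,g_1$ be the standard generators of $G$, given by loops about $0$
and $1$. The group $\GT$ consists of the automorphisms
$$g_0\mapsto g_0^\lambda,\qquad g_1\mapsto f^{-1}g_1^\lambda f$$
of $\hat G$ for which $\lambda\in\hat{\mathbb Z}^\times$, the element $f$
lies in the closed commutator subgroup, and Drinfeld's two-term, three-term
and pentagon equations hold \cite{Dr}. It embeds in $\Outs$, and its image
contains the image of $\GQ$ \cite{Ih}. We do not need the explicit form of
the equations.

\st{Theorem A.1}\cite{Be}~~{\it For every finite set
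$S\subset\P(\Qb)$, there is a non-constant rational function over
$\mathbb Q$ which maps $S$ into $\{0,1,\infty\}$ and has all its critical
values in $\{0,1,\infty\}$.}

\vskip .2cm

Including $0,1,\infty$ in $S$ makes the function a refining map.

\st{Theorem A.2}(Combinatorial Belyi cuspidalization \cite{Ts})~~{\it Let
$T=\P-\{0,1,\infty\}$ over $\Qb$. Let $\gamma:U\to T$ be a connected finite
\'etale cover, let $i:U\to T$ be an open immersion, and let $\sigma\in\GT$.
Then there are a connected finite \'etale cover $\gamma':U'\to T$, an open
immersion $i':U'\to T$, and an isomorphism $\alpha$ between the profinite
fundamental groups of $U$ and $U'$ so that
$\gamma'_*\circ\alpha=\sigma\circ\gamma_*$ and
$i'_*\circ\alpha=\sigma\circ i_*$ as outer homomorphisms.}

\vskip .2cm

Identifying $U'$ with its image under $i'$ gives Definition 3.1.

\st{Theorem A.3}\cite{Ja}~~{\it An automorphism of a non-abelian free
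profinite group which maps every open normal subgroup onto itself is inner.}

\section*{Appendix B-Curves and Jacobians}

\st{Theorem B.1}(Castelnuovo-Severi, see \cite{St})~~{\it Suppose that a
function field of one variable over $\Qb$ has genus $g$ and is generated by
two subfields of genera $g_1,g_2$, over which it has degrees $n_1,n_2$. Then
$$g\leq n_1g_1+n_2g_2+(n_1-1)(n_2-1).$$}

\st{Theorem B.2}\cite{Ra}~~{\it In characteristic zero, the Zariski closure
of a set of torsion points of an abelian variety is a finite union of
translates of abelian subvarieties.}

\vskip .2cm

The last statement is standard Kummer theory. It is used in this form in
\cite[Part III, Section 1]{Mo}.

\st{Theorem B.3}{\it Let $X$ be a curve with Jacobian $J$, let $E$ be a
non-empty finite set of points, and put $U=X-E$. Suppose that $X$ and the
points of $E$ are defined over $k\subseteq\Qb$. Let $\Lambda$ be
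$\hat{\mathbb Z}$ or ${\mathbb Z}_\ell$, and let $T_\Lambda J$ be the
corresponding Tate module. The residue map gives an exact sequence of
$Gal(\Qb/k)$-modules
$$0\to T_\Lambda J\to H^1(U,\Lambda(1))\to Div^0(E)\otimes\Lambda\to0.$$
The winding number class of a unit $u$ on $U$ is invariant and has residue
$\dv(u)$. The connecting homomorphism takes $D\in Div^0(E)$, up to sign, to
the Kummer class of $[D]\in J(k)$. Hence if $D$ is the residue of an
invariant class, then $[D]\in nJ(k)$ for every $n\geq1$ when
$\Lambda=\hat{\mathbb Z}$, and for every power $n$ of $\ell$ when
$\Lambda={\mathbb Z}_\ell$.}

\end{document}
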